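# Fast-forwarding random particle systems: exact simulation and random access in polylogarithmic time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Many random processes repeatedly pick a few of $n$ agents at random and update their states. We show that $n$ steps of such a process can be sampled exactly in time polynomial in $\log n$ and the number of states. Any single step, and the history of any agent, can be retrieved within the same bound. For population protocols and bounded chemical reaction networks, this is an exponential improvement over known exact simulators. For two-choice load balancing, it answers a question of Devroye and Los. It also gives stateless polylogarithmic access to linear and sublinear preferential attachment graphs of any fixed out-degree, including degree and random-neighbor queries.

## 1. Introduction

Even, Levi, Medina and Rosén [8] asked when questions about step $t$ of a Markov process can be answered without running $t$ steps. They gave polylogarithmic next-neighbor queries for random recursive trees and for Barabási–Albert trees. Their method uses the fact that linear attachment can be described by independent pointers. We answer their question for a broad class of nonlinear processes.

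### Previous results

To my knowledge, the best previous results are as follows.

- **Population protocols.** Berenbrink et al. [4] simulate $T$ interactions among $n$ agents with a fixed number of states in time $\tilde O(T/\sqrt n)$.
- **Reaction networks.** Petrack and Doty [13] extend that method. They simulate $\ell$ reactions among $n$ molecules in time $\tilde O(\ell/\sqrt n)$ in their best regime.
- **Two-choice load balancing.** Devroye and Los [7] sample the load histogram for $n$ balls and $n$ bins in time $O(\sqrt n\log^6 n)$. They ask whether polylogarithmic time is possible. Mansour et al. [12] compute the placement of a single ball locally, which does not give the histogram.
- **Linear preferential attachment.** Besides [8], Sanders and Schulz [15] compute out-edges locally. Biswas, Rubinfeld and Yodpinyanee [5, Table 1] list random-neighbor queries as unsolved.
- **Nonlinear preferential attachment** [11]. Allendorf et al. [1] generate the whole graph in linear time. No sublinear access was known.

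### Model

A *probe process* has $n\ge2$ agents with states in a finite set $Q$. An *attempt* draws agents $a_1,\dots,a_r$ independently and uniformly. It then either *fails*, changing nothing, or *succeeds* and gives these agents new states. The result depends only on their states, on which $a_i$ coincide, and on fresh random choices. A *step* is a successful attempt. We run $T$ steps, under three assumptions.

1. If the $a_i$ are distinct, with states $q_i$, the attempt scans them using a register with values in a set $H$. Starting from a fixed $h_0$, it draws $h_i$ from a distribution $F_i(h_{i-1},q_i)$. The value $h_r$ determines success. On success, $a_i$ gets the state $B_i(q_i,h_{i-1},h_i,h_r)$. Put $k=\max(|Q|,|H|)$. If some $a_i$ coincide, the rule is arbitrary.
2. The rule can be evaluated in time $\mathrm{poly}(k,r,\log n)$. Its random choices are from explicit lists of outcomes, whose probabilities can be computed to $b$ bits in time $\mathrm{poly}(k,r,\log n,b)$.
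3. In every configuration reachable in fewer than $T$ steps, an attempt fails with probability at most $1/n$.

For constant $r$, every rule satisfies assumption 1 with $k=|Q|^{O(1)}$.

Our algorithms have random access to a tape of independent fair bits, and we count bit operations. They are *stateless*: each answer depends only on the query and the tape. Drawing tape bits on first use and storing them gives an on-the-fly generator in the sense of [8].

### Results

**Theorem 1.** Given a probe process, a number $T\ge 1$, and the initial number of agents in each state, a stateless algorithm answers the following queries. (Agents are numbered in order of initial state.)

- *Counts:* the number of agents in each state after $T$ steps.
- *Step$(t)$:* the agents drawn in step $t$, their old and new states, and the random choices made.
- *History$(a)$:* the steps in which agent $a$ is drawn.

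All answers describe one execution, which has exactly the law of the process. For every $0<\delta<1/2$, with probability at least $1-\delta$, every query takes time
$$\lceil T/n\rceil\cdot\mathrm{poly}\big(k,r,\log(nT/\delta)\big).$$

The algorithm does not depend on $\delta$, so this also bounds the moments of its running time.

**Corollary 2.** The following can be sampled exactly in the stated expected time.

(a) The state counts of a $k$-state population protocol after $T$ interactions, in time $\lceil T/n\rceil\,\mathrm{poly}(k,\log nT)$.

(b) The two-choice load histogram for $T$ balls and $n$ bins, in time $\mathrm{poly}(\lceil T/n\rceil,\log n)$.

(c) The state at time $\tau$ of a fixed stochastic mass-action reaction network in volume $n$, in time $\lceil\tau\rceil\,\mathrm{polylog}(n\lceil\tau\rceil)$. Here $\tau$ and the rate constants are rational, and all reachable states must have $O(n)$ molecules.

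The preferential attachment multigraph $\mathrm{PA}(n,m,f)$ starts with vertex 1 carrying $m$ loops. Each vertex $t=2,\dots,n$ then chooses $m$ earlier endpoints independently, taking $v$ with probability proportional to $f(\deg v)$. The model of [8] is $m=1$, $f(d)=d$.

Fix $f\ge1$, with $f(d)$ computable to $b$ bits in time $\mathrm{poly}(d,b)$. Assume one of the following:

- **(S)** $f(d)\le Cd^\alpha$ for constants $C$ and $0\le\alpha<1$;
- **(A)** $f(d)=ad+a'$ for all $d\ge d_0$, for constants $a\ge 0$, $a'$ and $d_0$.

This includes $f(d)=d^\alpha$ for every rational $\alpha\in[0,1]$.

**Theorem 3.** For every constant $c$, a stateless algorithm gives access to an exact sample of $\mathrm{PA}(n,m,f)$. Given $v$, it returns the endpoints chosen by $v$, the degree of $v$, or the $i$-th entry of the adjacency list of $v$, in an order fixed by the tape. With probability at least $1-n^{-c}$, every query takes time $\mathrm{poly}(m,\log n)$.

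Taking $i$ uniformly at random gives a random neighbor, counted with multiplicity.

The polynomials have large degree, and I make no claim of practical speed. The results do not cover superlinear $f$, or global counts at adaptively chosen past times.

### Idea

Earlier simulators batch about $\sqrt n$ steps, so that few agents are drawn twice. We batch $n/\mathrm{poly}(r,\log n)$ steps. Their dependencies form a random network with small components, almost all of them trees. There are too many tree shapes to enumerate.

We therefore give the network bounded degree and evaluate it by a message-passing protocol that sends $O(1)$ short messages over each edge. Its nodes then have few possible histories. We run the protocol on the *number* of nodes with each history, without constructing the network. Given these numbers, the network is still a union of uniform matchings, and this provides random access.

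## 2. Sampling tools

These tools are essentially known. Part (a) follows Devroye [6]. Part (c) uses the permutation of Granboulan and Pornin [10] and interval splitting as in [9].

**Lemma 4.** Each of the following can be done exactly. Except with probability $\delta$, it takes time polynomial in $\log(N/\delta)$, and in (b) also in $K$ and the cost of computing the probabilities.

(a) Sample $\mathrm{Bin}(N,1/2)$, a hypergeometric variable with parameters at most $N$, or a Poisson variable whose mean is a ratio of integers at most $N$.

(b) Sample a multinomial vector with $N$ trials and $K$ categories.

(c) For a uniform permutation $\sigma$ of $[N]$ defined by the tape, compute $\sigma(x)$, $\sigma^{-1}(y)$, or the *rectangle count* $|\sigma([x])\cap[y]|$.

*Proof.* (a) The law $\pi$ is log-concave and has an explicit mode $\mu$. The ratios $\pi(\mu\pm j)/\pi(\mu)$ can be computed to any precision in polynomial time using $\ln\Gamma$.

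On each side of $\mu$, try $w=1,2,4,\dots$ until an estimate of $\pi(\mu\pm w)/\pi(\mu)$, accurate to $1/8$, is at most $3/8$. Log-concavity then gives $\pi(\mu\pm j)\le\pi(\mu)2^{-\lfloor j/w\rfloor}$. Either $w=1$ or the test failed at $w/2$, so $w\pi(\mu)\le8$. This envelope has total mass at most 32.

Use rejection sampling from the envelope. Each acceptance test compares against a lazily drawn uniform number, and is undecided after $b$ bits with probability $O(2^{-b})$.

(b) Imagine $N$ uniform points in $[0,1]$, classified by the cumulative probabilities. Split dyadic intervals recursively using $\mathrm{Bin}(\cdot,1/2)$. At depth $b$, compute the thresholds to $b$ bits, and continue only in the $O(K)$ nonempty intervals that might contain one. Some point survives to depth $b$ with probability $O(NK2^{-b})$.

(c) Represent a uniform subset of $[N]$ of size $\lfloor N/2\rfloor$ by hypergeometric splits along a balanced binary tree. Rank and select queries in the subset or its complement follow one path of this tree. Map the subset to the lower half of the range and its complement to the upper half, and recurse. The result is a uniform permutation. Each of the three queries follows one path of this recursion. ∎

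Each sampler call below reads its own segment of the tape, addressed by its place in the construction.

## 3. A batch of attempts as a random network

Put
$$R=r+\lceil\log_2n\rceil,\qquad 1\le M\le \frac{n}{16R^2},\qquad S=RM.$$
Assume that at least $M$ steps remain. We describe an experiment, called a *window*, that performs at most $M$ attempts.

The network has $n$ *sources*, $n$ *sinks*, and $S$ *slots*. The slots form $R$ columns of size $M$. Sources and slots have a port named `next`. Sinks and slots have a port named `prev`. Slots also have a `left` port, except in column 1, and a `right` port, except in column $R$. There are two kinds of edges.

- *Links* form a uniform bijection from the `next` ports to the `prev` ports. They split the nodes into $n$ *lists*, each running downstream from a source to a sink, and possibly some cycles of slots.
- *Rails* form, independently for each $i<R$, a uniform bijection from the `right` ports of column $i$ to the `left` ports of column $i+1$. They split the slots into $M$ paths, called *gates*.

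Label the sources with states according to the current counts. For each $q$, assign the agents in state $q$ to the sources labeled $q$ by an independent uniform bijection. Each list now belongs to one agent.

Independently, order the gates uniformly at random. Order the slots by gate and then by column. The words *earlier* and *later* always refer to these orders.

A slot is *live* if it lies on a list and all slots downstream of it are later than it. The first $r$ live slots of a gate are *active*.

Now go through the gates in order. A gate with $r$ active slots performs an attempt on the agents whose lists contain those slots. A gate with fewer does nothing. Call a gate *idle* if it does nothing or its attempt fails.

**Lemma 5.** Given the earlier attempts, each attempt of the window draws $r$ independent uniform agents. The probability of at least $s$ idle gates is at most $8^{-s}$.

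*Proof.* We use the Chinese restaurant construction of a uniform permutation [14]. Fix the rails, the order and the assignment of agents, and number the slots $1,\dots,S$ in order. Let $\pi_j$ be the link structure obtained by splicing out all slots later than $j$.

Then $\pi_j$ arises from $\pi_{j-1}$ by inserting slot $j$ into one of the $n+j-1$ existing links, or by making it a loop. The final structure corresponds bijectively to $\pi_0$ together with these choices. Hence the choices are independent and uniform.

Slot $j$ is live exactly when it is inserted into a link entering a sink. Each list has exactly one such link. So, given $\pi_{j-1}$, slot $j$ is live on the list of any specified agent with probability $1/(n+j)$. Thus slots are live independently, and the agents of the live slots are independent and uniform. This proves the first claim.

A slot is not live with probability at most $S/n\le1/(16R)$. With $L=R-r$, a gate has fewer than $r$ live slots with probability at most $\binom RL(16R)^{-L}\le1/n$. By assumption 3, each gate is therefore idle with probability at most $2/n$, given the earlier gates. Finally, $\binom Ms(2/n)^s\le8^{-s}$. ∎

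**Lemma 6.** With probability at least $1-(M+1)2^{-s}$, every component of the network has at most $s$ gates, and at most $s$ components contain a cycle.

*Proof.* Fix the rails, contract each gate, and delete the sources and sinks, which are leaves. This gives a multigraph on the gates. Any $j$ specified slot-to-slot links are all present with probability at most $n^{-j}$.

A component with more than $s$ gates contains a tree with $s$ links. Specify it by a root gate, a plane tree shape, and, for each edge, a port of the parent gate and a slot at the other end. The expected number of such trees is at most
$$M\,4^s(2RS/n)^s\le M2^{-s}.$$

There are at most $(2R^2M)^\ell$ possible cycles of length $\ell\ge1$, including loops and double edges. Also $\sum_{\ell\ge1}(2R^2M/n)^\ell\le1/7$. So $s$ disjoint cycles exist with probability at most $7^{-s}$. ∎

A component with at most $s$ gates has at most $3Rs$ nodes.

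## 4. Running a protocol on counts

Give each node a *type* and each port a *color*, determined by its node's type. Initially the type records only whether the node is a source, sink or slot, together with its state or column. All link ports have one color, and the rail ports between columns $i$ and $i+1$ have color $i$.

A wiring is *admissible* if it matches all ports, joins `next` to `prev` and `right` to `left`, and joins only equal colors. The *census* lists the types that occur and their multiplicities. Initially the following holds.

> **(U)** Given the types of all nodes, the wiring is uniform among admissible wirings.

A *round* consists of two operations.

- **Toss.** A node may draw an outcome from a distribution determined by its type, independently of the other nodes. It appends the outcome to its type.
- **Send.** One port name is selected; the four names take turns. Each node with that port sends on it a message determined by its type, possibly blank. A nonblank message, with its round number and direction, is appended to the types of both endpoints and the colors of both ports.

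The rules may also depend on the round number and on earlier censuses.

**Lemma 7.** A round preserves (U). The new census can be sampled exactly from the old one by Lemma 4, with a number of calls polynomial in the numbers of types and outcomes.

*Proof.* Given the types, the tosses are independent of the wiring. They split each type multinomially.

For a send, fix the old types. The new types specify the message received at every receiving port. The wirings that produce these new types are exactly those that join each sending port to a port with the same old color and the same message. These are the newly admissible wirings. A uniform distribution conditioned on a subset is uniform, so (U) persists.

By (U), the messages sent on a given color are dealt to the receiving ports of that color in uniformly random order, independently for different colors. Each node has at most one receiving port in a round. For each color, we therefore sample how many receivers of each type get each message. This is sampling without replacement, and takes one hypergeometric variable per pair of type and message. ∎

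The use of such hypergeometric tables follows [4].

## 5. A protocol that evaluates the window

The protocol has three phases. Nodes send each message at the first opportunity. A phase ends after four consecutive rounds with only blank messages.

### Phase 1: rooting the trees

A node that has received a message on all its ports but one sends one message on the remaining port. The recipient is its *parent*. The message is the sum of those it received, plus 1 if the node is in column 1. A node that receives on all its ports without sending is a *root*.

In a tree component, the nodes that have not yet sent form a subtree, and its leaves are the next to send. Two nodes never send to each other in the same round, because the ends of an edge have different names. So the component ends with exactly one root.

Nodes on a cycle never send and never become roots. Hence the components with cycles are exactly those containing a *stuck* node, meaning one that has neither sent nor become a root.

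We now remove these components. Starting from a stuck node, reveal its component one edge at a time. By (U), the partner of a port is uniform among the unmatched compatible ports. It can therefore be sampled from the census and the list of nodes already revealed. Repeat until no stuck node remains. Given everything revealed, (U) holds for the remaining nodes.

In each removed component, draw a uniform order of its gates and perform their attempts explicitly. The next two phases involve only tree components.

### Phase 2: finding the live slots

Sending the position of a gate in the global order would create too many types. We send ranks within subtrees instead, as in Atkinson's method for counting linear extensions of a tree [2].

Let $G_v$ be the set of gates whose column-1 slot lies in the subtree of $v$. From Phase 1, node $v$ knows $|G_c|$ for each child $c$.

Define a word $w_v$ by listing $G_v$ from earliest to latest. Write the letter $c$ for a gate of $G_c$. If $v$ is in column 1, write the letter $*$ for its own gate. There are at most five letters.

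An order on $G_v$ is equivalent to $w_v$ together with orders on the sets $G_c$. Therefore a uniform order on the gates of a component is equivalent to *independent uniform words* $w_v$ with the known letter counts.

Give each edge a direction and a *key*.

- A rail points right. Its key is the gate containing it.
- A link points upstream. Its key is the earliest gate with a slot downstream of the link, or $\infty$ if there is none.

Removing an edge splits its tree in two. In both cases, the column-1 slot of a finite key lies on the side from which the edge points.

Each edge carries one message, in its direction. The message is $\infty$ if the key is $\infty$. Otherwise it is
$$\rho=\#\{g\in G_c: g\text{ is not later than the key}\},$$
where $c$ is the child endpoint of the edge.

These messages can be computed locally. Sinks send $\infty$. A slot $v$ waits for its messages on `next` and, if it has that port, on `left`. Let $\gamma$ be its gate and let $\lambda$ be the key of its `next` link. It locates $\gamma$, and $\lambda$ if finite, in $w_v$ as follows.

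- If $v$ is in column 1, then $\gamma$ is the letter $*$.
- A key received from a child $c$ with message $\rho$ is the $\rho$-th occurrence of $c$.
- A key received from the parent with message $\rho$ is outside $G_v$. It lies in the gap after the first $\rho$ letters.

The two keys are distinct because the component is a tree, and at most one comes from the parent. So $w_v$ determines which is earlier.

The slot is live exactly when $\gamma$ is earlier than $\lambda$, where $\infty$ counts as latest. The key on its `right` port is $\gamma$. The key on its `prev` port is the earlier of $\gamma$ and $\lambda$. To send a finite key to a child $c$, the slot counts the letters $c$ up to the key's location. A finite key sent to the parent lies in $G_v$, and the slot sends its position in $w_v$.

Every orientation of a tree is acyclic, so all these messages are eventually sent.

**The word is not stored in the type.** The slot only tosses its *outcome*, which consists of its liveness and its outgoing messages. It uses the law induced by a uniform word. This is correct because its incoming messages depend only on other nodes' words. Afterwards, the words can be recovered independently, each uniform among the words that give the recorded outcome.

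The outcome can be computed by reading $w_v$ once, keeping the current letter counts and the letter counts at the two keys. In a component with at most $s$ gates, this computation has $s^{O(1)}$ states. Dynamic programming therefore counts the words with each outcome, and samples among them, in time polynomial in $s$.

### Phase 3: performing the attempts

Each source sends its state downstream. A register $(j,h)$ travels right along each gate, starting as $(0,h_0)$.

A slot waits for the register and for a state $q$ on `prev`. It is active if it is live and $j<r$. An active slot tosses $h'\sim F_{j+1}(h,q)$ and passes on $(j+1,h')$. Other slots pass the register unchanged. The final register is then relayed from column $R$ back to column 1.

On learning the final register, each slot sends a state on `next`. If the slot is active and the final register shows a complete, successful attempt, it sends $B_{j+1}(q,h,h',h_r)$. Otherwise it sends $q$.

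**Lemma 8.** Run the three phases, recover the words, and interleave the orders of the components uniformly at random. The resulting network, order and attempts have the law of Section 3, and the sinks hold the final states. On the event of Lemma 6, the protocol uses $O(Rs)$ rounds and $(kRs)^{O(1)}$ types.

*Proof.* A uniform order on all gates is equivalent to independent uniform orders on the components together with a uniform interleaving. Different components involve disjoint sets of agents. Components with cycles were evaluated explicitly. We showed above that Phase 2 gives the correct order and liveness on trees.

In Phase 3, a gate waits only for gates linked into it. This relation orients a tree, so there is no deadlock.

In a tree component, the slots of a gate lie on distinct lists, so assumption 1 applies. The active slots on a list appear from earliest to latest, and all other slots forward the state unchanged. By induction on the order of the gates, each active slot receives the state of its agent just before that attempt. Each sink receives the final state.

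Each edge carries at most four nonblank messages. Every unfinished component sends one in any four consecutive rounds of a phase. Since components have at most $3Rs$ nodes, there are $O(Rs)$ rounds.

A node has at most four ports and makes at most two tosses. Its type thus consists of $O(1)$ entries, each with $(kRs)^{O(1)}$ possible values. ∎

## 6. Proof of Theorem 1

If $n<16R^2$, direct simulation meets the bound. Otherwise let $M_0=\lfloor n/(16R^2)\rfloor$. Run successive windows with $M=\min(M_0,\text{steps remaining})$ until $T$ steps have been performed. By Lemma 5, this is an exact execution.

Each window has no idle gate with conditional probability at least $7/8$, and at most $\lceil T/M_0\rceil$ such windows can occur. By a Chernoff bound, except with probability $\delta/3$, the number of windows is
$$O\big(R^2\lceil T/n\rceil+\log(1/\delta)\big).$$

Take $s$ to be a large constant times $\log(nT/\delta)$. Except with further probability $\delta/3$, all these windows satisfy the event of Lemma 6 and have at most $s$ idle gates. Call a quantity *small* if it is $\mathrm{poly}(k,r,\log(nT/\delta))$.

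**Counts.** By Lemmas 7 and 8, the final census of a window, and its removed components, can be sampled from its initial counts in small time. They give the next counts and the number of idle gates. Every query begins by recomputing these data for all windows from the tape.

**Access to a window.** Call the nodes of final type $\tau$ by the pairs $(\tau,1),(\tau,2),\dots$. Treat each node of a removed component as a type of its own.

For each color in the tree components, number the ports on either side using the census, and match them by an independent permutation from Lemma 4(c). By (U), this gives the correct conditional law of the network up to relabeling its nodes. Use further independent permutations to assign agents to sources.

We can now follow any edge in either direction, and so explore any component in small time. We recover its words using tape segments addressed by its nodes. This gives the order of its gates and all their attempts.

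**Positions of gates.** List the components, with the removed ones first and the trees in order of their roots $(\tau,i)$. The type of a root gives the number of gates in its tree. So we can allot consecutive intervals of $[M]$ to the components, with lengths equal to their numbers of gates. The census lets us pass between a component and its interval.

Take an independent uniform permutation $\sigma$ of $[M]$. The gates of a component with interval $I$ receive the positions $\sigma(I)$, sorted to agree with that component's order. This is a uniform interleaving. To find the gate at position $p$, explore the component whose interval contains $\sigma^{-1}(p)$.

The type of a column-1 slot shows whether its gate is idle. We list the at most $s$ idle gates and compute their positions. Skipping these positions converts between gate positions and step numbers.

**Following agents.** At each window boundary, name the agents in state $q$ as $(q,1),(q,2),\dots$. At the end of a window, assign these names in the order of the sinks $(\tau,i)$. Exploring one component converts an agent's name across a window in either direction. Lemma 5 holds for any naming determined by the earlier windows.

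For History$(a)$, follow the agent through all windows and report its active slots in non-idle gates. For Step$(t)$, find the gate and trace its $r$ agents back to the start. Both queries take small time per window.

Over all queries, there are $\mathrm{poly}(n,T,k,r,\log(1/\delta))$ possible sampler calls. By Lemma 4 and a union bound, all of them take small time except with probability $\delta/3$. ∎

## 7. Proof of Corollary 2

(a) Take $r=2$, and let an attempt fail when $a_1=a_2$. This has probability $1/n$. The register stores first $q_1$ and then the pair of new states.

(b) The agents are the bins. Each ball goes to the less loaded of two drawn bins, with ties going to the first. The state is the load, capped at $K=12\lceil T/n\rceil+4\lceil\log_2n\rceil$.

Each bin is drawn $\mathrm{Bin}(2T,1/n)$ times. So some bin reaches the cap with probability at most $n2^{-K}\le n^{-3}$. If none does, the counts are those of the uncapped process. Otherwise, read all drawn pairs using Step queries and replay them without the cap.

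The output is exact. By Cauchy–Schwarz, the replay adds only $\mathrm{poly}(\lceil T/n\rceil,\log n)$ to the expected time.

(c) Suppose there are never more than $Cn$ molecules, with $C$ an integer. Use $N=2Cn$ agents, where those that are not molecules are *blank*. Let reaction $j\in[J]$ have $o_j$ reactants and rate $\kappa_jn^{1-o_j}X_j$. Here $X_j$ counts the ordered tuples of distinct molecules that match its reactant list. Put $A=\max_j\kappa_j(2C)^{o_j}$.

An attempt picks $j$ uniformly and sets aside its first $\max_i o_i$ probes for reactants. It uses $O(\log n)$ further probes to find enough distinct blanks for the products of any reaction. It fails if it cannot, which has probability at most $1/N$ for large $n$.

If the first $o_j$ probes are distinct and match the reactant list, the reaction fires with probability $\kappa_j(2C)^{o_j}/A$. The reactants become blank and the products replace blanks. Otherwise the step changes nothing.

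Given the configuration, failure is independent of this test. So a step fires reaction $j$ with probability equal to its rate divided by $JAn$. Running $\mathrm{Poisson}(JAn\tau)$ steps is therefore the standard uniformization of the continuous-time chain. ∎

## 8. Proof of Theorem 3

### Encoding the graph process

Choose a threshold $K\ge4m$. In case (A), take $K=\max(4m,d_0)$. In case (S), put $a=0$; we choose $K=\mathrm{poly}(m,\log n)$ at the end. We first generate the graph for
$$\tilde f(d)=f(\min(d,K))+a\max(d-K,0),$$
which equals $f$ in case (A). In this section, *small* means $\mathrm{poly}(m,\log n)$.

A vertex of degree $d$ is represented by one *vertex agent* and $\max(d-K,0)$ *tokens*. The vertex agent has state $\min(d,K)$ and weight $f(\min(d,K))$. All tokens have the same state and weight $a$. They play the role of the edge list in [3]. The remaining agents are blank, with weight 0. Let $w$ be a small integer bounding all weights.

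An attempt consumes its probes in $2m+1$ consecutive searches. It repeats the following pair of searches $m$ times:

1. Probe until an agent is *accepted*. Each probed agent is accepted with probability its weight divided by $w$.
2. Probe until an unreserved blank appears, and reserve it.

The last search reserves one more blank. The attempt fails if its $r$ probes run out.

On success, the last blank becomes a vertex agent in state $m$. Then, for $j=1,\dots,m$, consider the $j$-th accepted agent. If it is a vertex agent whose current state is below $K$, increment its state. Otherwise the $j$-th blank becomes a token, which we call an *offspring* of that agent and which represents the same vertex.

Success depends only on the lengths of the searches. Given these lengths, the accepted agents are independent and chosen in proportion to weight. The agents representing a vertex of degree $d$ have total weight $\tilde f(d)$. So each step adds one vertex of $\mathrm{PA}(n,m,\tilde f)$ with the correct law.

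For distinct probes, the register stores only the index of the current search and the kind of agent last accepted: a vertex agent below $K$, a vertex agent at $K$, or a token. Thus $k=O(K)$.

Grow the graph in stages, from $t$ to $\min(2t,n)$ vertices. At the start of a stage, add blanks to make $N=8(m+1)t$ agents. At most $N/4$ agents become nonblank during the stage, and at least $t$ have weight at least 1. So each probe ends the current search with probability at least $1/(8(m+1)w)$. A suitable $r=O(m^2w\log(mn))$, with $r\ge\lceil\log_2N\rceil$ in all stages, makes the failure probability at most $1/N$.

Generate the first $t_0=\min(n,64r^2)$ vertices explicitly. Afterwards $N\ge16R^2$, and we apply the construction of Theorem 1 to each of the $O(\log n)$ stages. With probability at least $1-n^{-c-1}$, the total number of windows, the component sizes and the costs of Step and History are all small.

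### Endpoints

Step finds the agent of a vertex, and History finds the step at which an agent was born. To find an endpoint chosen by $v$, start at the accepted agent. Follow the offspring relation backward until reaching a vertex agent or the explicit initial graph.

Consecutive births on this chain share an agent. So the births within one window lie in one component, and the whole chain has small length.

### Degrees and adjacency lists

Each edge into $v$ either incremented its vertex agent or created one of its tokens. History and the initial graph list the edges of the first kind. It remains to count and index the tokens of $v$, which may be polynomially many.

Call a token a *founder* if it belongs to the initial graph or is an offspring of a vertex agent. Its *clan* consists of itself and all its descendants under the offspring relation. The founders of $v$ are listed by History and the initial graph, so their number is small. We now name tokens so that **each clan is an interval of names at every window boundary**.

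Add a fourth phase to the protocol. Each link carries upstream the number of tokens that descend from its list's agent through slots downstream of the link.

- Sinks send 0.
- When a slot at which a token is born receives $x$ on `next`, it sends $1+x$ leftward. This value is relayed to the slot that accepted the agent of which the token is an offspring.
- That accepting slot adds the relayed value to the value it passes upstream. All other slots pass their value upstream unchanged.

The rail segments used are disjoint, because each blank search directly follows its acceptance. So each edge carries at most one more message, of value at most $ms$. Each message waits only for messages on other edges of its sender, so there is no deadlock in a tree. The bounds of Lemma 8 remain valid. In removed components we compute the same values directly.

The type of each old token's source now gives its number of descendants born in the window. The type of each new founder's birth slot gives the size of its clan.

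At the end of the window, name the tokens in the following order. First list the old tokens by their old names, each followed by its new descendants in order of birth. Then list the clans of new founders, ordered by their birth slots $(\tau,i)$, each in order of birth. Clans remain intervals.

Let $P(x)$ be the total size of the blocks headed by the first $x$ old tokens. If a source of type $\tau$ has $c_\tau$ new descendants, then
$$P(x)=\sum_\tau(1+c_\tau)\cdot\#\{y\le x:\text{old token }y\text{ is assigned to a source of type }\tau\}.$$
The assignment is a permutation from Lemma 4(c), and the sources of one type are consecutive. So each count in this sum is a difference of two rectangle counts.

Hence $P$ can be evaluated in small time, and inverted by binary search. The offsets of new clans come directly from the census. Positions inside a block are found by exploring one component. Thus names can still be converted across a window in both directions, as Section 6 requires.

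A clan with interval $[x,y]$ before a window has interval $[P(x-1)+1,P(y)]$ after it. We can therefore compute the final interval of every clan of $v$. Their lengths give the number of tokens of $v$, and hence its degree. To return the neighbor corresponding to a position in one of these intervals, trace that token back to its birth step. This proves case (A).

### Removing the cap in case (S)

We have $1\le\tilde f\le CK^\alpha$. So each choice of vertex $t$ hits a given earlier vertex with conditional probability at most $CK^\alpha/(t-1)$. The number of edges that a vertex receives is thus dominated by a sum of independent indicators with mean at most
$$\mu=mCK^\alpha(1+\ln n).$$

Since $\alpha<1$, there is a small $K\ge\max\{4m,\,12\mu,\,2(c+2)\log_2n\}$. A vertex of degree above $K$ has received more than $K/2\ge6\mu$ edges. By a Chernoff bound, such a vertex exists with probability at most $n2^{-K/2}\le n^{-c-1}$.

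This event is visible in the final counts, because it occurs exactly when a token exists. If it occurs, write out the graph through the first step that creates a token, and continue by direct simulation with $f$ on a fresh part of the tape. Before that step, $f$ and $\tilde f$ agree on all degrees present. The resulting graph therefore has exactly the law $\mathrm{PA}(n,m,f)$, and the time bound fails with probability at most $2n^{-c-1}\le n^{-c}$. ∎

## References

1. D. Allendorf, U. Meyer, M. Penschuck, H. Tran. Parallel and I/O-efficient algorithms for non-linear preferential attachment. arXiv:2211.06884.
2. M. D. Atkinson. On computing the number of linear extensions of a tree. *Order* 7, 1990.
3. V. Batagelj, U. Brandes. Efficient generation of large random networks. *Phys. Rev. E* 71, 2005.
4. P. Berenbrink, D. Hammer, D. Kaaser, U. Meyer, M. Penschuck, H. Tran. Simulating population protocols in sub-constant time per interaction. ESA 2020. arXiv:2005.03584.
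5. A. S. Biswas, R. Rubinfeld, A. Yodpinyanee. Local access to huge random objects through partial sampling. ITCS 2020. arXiv:1711.10692.
6. L. Devroye. A simple generator for discrete log-concave distributions. *Computing* 39, 1987.
7. L. Devroye, D. Los. An asymptotically optimal algorithm for generating bin cardinalities. arXiv:2404.07011.
8. G. Even, R. Levi, M. Medina, A. Rosén. Sublinear random access generators for preferential attachment graphs. ICALP 2017. arXiv:1602.06159.
9. O. Goldreich, S. Goldwasser, A. Nussboim. On the implementation of huge random objects. *SIAM J. Comput.* 39, 2010.
10. L. Granboulan, T. Pornin. Perfect block ciphers with small blocks. FSE 2007.
11. P. L. Krapivsky, S. Redner, F. Leyvraz. Connectivity of growing random networks. *Phys. Rev. Lett.* 85, 2000.
12. Y. Mansour, A. Rubinstein, S. Vardi, N. Xie. Converting online algorithms to local computation algorithms. ICALP 2012.
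13. J. Petrack, D. Doty. Exactly simulating stochastic chemical reaction networks in sub-constant time per reaction. arXiv:2508.04079.
14. J. Pitman. *Combinatorial Stochastic Processes.* Springer, 2006.
15. P. Sanders, C. Schulz. Scalable generation of scale-free graphs. *Inform. Process. Lett.* 116, 2016.
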